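# Positivity of Kerov polynomials for Jack and spin characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lassalle's 2009 conjecture: one-cycle Jack characters, and all signed cumulants of Jack characters, are polynomials with nonnegative integer coefficients in $\alpha$, $1-\alpha$ and the free cumulants of the Young diagram. We express every coefficient as a weighted count of maps on surfaces, orientable or not. We also prove a Kerov positivity theorem for the spin characters of the symmetric groups. All of these results come from one noncommutative fixed-point equation.

## 1. Introduction

Kerov and Biane showed that normalized characters of the symmetric groups are universal polynomials in the free cumulants of the Young diagram [Bi]. The leading terms govern limit shapes of random diagrams, and the degrees of the cumulants of characters govern their Gaussian fluctuations. Matsumoto and Śniady [MS] extended this asymptotic theory to spin characters. Their main algebraic step is a degree bound for cumulants.

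For ordinary characters, the exact structure behind such bounds is known. Féray [F] proved Kerov's conjecture that the coefficients are nonnegative integers, and Dołęga, Féray and Śniady [DFS] found what they count. This paper establishes the same structure for Jack characters and for spin characters.

For Jack characters, positivity was conjectured by Lassalle [L, Conjecture 1.2]; see also [Ś1, Conjecture 0.6]. To my knowledge, the best previous results are the following.

- Féray and Śniady [FS] interpreted the coefficients at the special values $\alpha=2$ and $\alpha=1/2$.
- Dołęga and Féray [DF] proved that the coefficients are polynomials in $\alpha$.
- Śniady [Ś2] proved positivity for the top-degree part of a one-cycle character.
- Ben Dali and Dołęga [BD] proved integrality of the coefficients. They also proved a different conjecture of Lassalle, on positivity in Stanley's coordinates.

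For spin characters, Matsumoto [M] asked what the counterpart of Kerov polynomials is. He proposed one and conjectured its positivity.

### 1.1. Characters and cumulants

Write $\mathbb N=\{0,1,2,\dots\}$ and $z_\rho=\prod_j j^{m_j(\rho)}m_j(\rho)!$. Let $P$ be a polynomial in $p_1,p_2,\dots$, homogeneous of degree $n$ for $\deg p_j=j$, in which $p_1^n$ has coefficient $1$. For a nonempty partition $\mu=(\mu_1,\dots,\mu_\ell)$, put $D_\mu=\prod_i\mu_i\,\partial/\partial p_{\mu_i}$ and

$$
\mathrm{Ch}_\mu=D_\mu P\big|_{p=(1,0,0,\dots)},\qquad
\widetilde{\mathrm{Ch}}_\mu=(-1)^{\ell-1}D_\mu\log P\big|_{p=(1,0,0,\dots)}. \tag{1}
$$

Thus $\widetilde{\mathrm{Ch}}_k=\mathrm{Ch}_k$ and $\widetilde{\mathrm{Ch}}_{k,l}=\mathrm{Ch}_k\mathrm{Ch}_l-\mathrm{Ch}_{k,l}$. In general, summing over set partitions $\Pi$ of $\{1,\dots,\ell\}$,

$$
\mathrm{Ch}_\mu=\sum_\Pi(-1)^{\ell-|\Pi|}\prod_{b\in\Pi}\widetilde{\mathrm{Ch}}_{(\mu_i)_{i\in b}}. \tag{2}
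$$

Let $G(z)=\sum_{k\ge0}M_kz^{-k-1}$ with $M_0=1$ and $M_1=0$. Its *Boolean cumulants* $B_d$ and *free cumulants* $R_d$ are defined by

$$
z-\frac1{G(z)}=\sum_{d\ge2}B_d\,z^{1-d}=\sum_{d\ge2}R_d\,G(z)^{d-1}. \tag{3}
$$

### 1.2. The Jack case

Let $\alpha>0$ and $\beta=1-\alpha$. For a partition $\lambda$, take $P=J^{(\alpha)}_\lambda$, the Jack polynomial written in power sums. Then $\mathrm{Ch}_\mu(\lambda)$ is the *Jack character*. It equals Lassalle's $\vartheta^\lambda_\mu$ when $\mu$ has no part $1$, and at $\alpha=1$ it is the usual normalized character. For any $N\ge\ell(\lambda)$, take

$$
G(z)=\frac1{z+N}\prod_{i=1}^N\frac{z-\alpha\lambda_i+i}{z-\alpha\lambda_i+i-1}. \tag{4}
$$

This is the Cauchy transform of Kerov's transition measure of $\lambda$, drawn with boxes of size $\alpha\times1$.

**Theorem 1 (Lassalle's conjecture).** *For every nonempty partition $\mu$ there is a polynomial $\mathcal K_\mu\in\mathbb N[\alpha,\beta,R_2,R_3,\dots]$ such that, for all $\lambda$ and all $\alpha>0$,*

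$$
\alpha\,\widetilde{\mathrm{Ch}}_\mu(\lambda)=\mathcal K_\mu\big(\alpha,\,1-\alpha,\,R_2(\lambda),R_3(\lambda),\dots\big).
$$

*It is homogeneous of weight $|\mu|-\ell(\mu)+2$ when $\alpha,\beta,R_d$ have weights $2,1,d$. Each of its monomials contains some $R_d$.*

For example,

$$
\begin{aligned}
\mathcal K_4&=R_5+\beta(6R_4+R_2^2)+(5\alpha+11\beta^2)R_3+(7\alpha\beta+6\beta^3)R_2,\\
\mathcal K_{2,2}&=4R_4+2R_2^2+10\beta R_3+(2\alpha+6\beta^2)R_2 .
\end{aligned}
$$

Lassalle's free cumulants are $\alpha^{-d}R_d$. His polynomial $\widetilde K_\mu$ is therefore $\alpha^{-1}\mathcal K_\mu(\alpha,\beta,\alpha^2R_2,\alpha^3R_3,\dots)$, which lies in $\mathbb N[\alpha,\beta,R_2,\dots]$ as he conjectured. The formulation in [Ś1] concerns $\mathcal K_\mu(1,\gamma,R_2,\dots)$, where $\gamma=\alpha^{-1/2}-\alpha^{1/2}$.

We can also say what the coefficients count. A *map* is a connected bipartite ribbon graph with at least one edge, orientable or not, rooted at an oriented corner of a black vertex. Maps are counted up to isomorphism. Faces are boundary components, and the *degree* of a face is its number of black corners.

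Write $\mathcal N(A)$ for the set of neighbours of a set $A$ of black vertices. Following [DFS], an *expander* is a map $\mathfrak m$ with a function $d$ from its black vertices to $\{2,3,\dots\}$ such that

$$
\sum_{v\in A}(d(v)-1)\le|\mathcal N(A)|
$$

for every nonempty $A$, with equality exactly when $A$ is the set of all black vertices. In Section 5 we attach to each expander two explicit integers $h,t\ge0$, with $2h+t$ equal to the Euler genus of $\mathfrak m$.

**Theorem 2.** *Let $\bar\mu=(\mu_2,\dots,\mu_\ell)$. Then*

$$
\mathcal K_\mu=z_{\bar\mu}\sum_{(\mathfrak m,d)}\Big(\frac\alpha2\Big)^{h}\beta^{\,t}\prod_{v\text{ black}}R_{d(v)},
$$

*where the sum is over expanders whose root face has degree $\mu_1$ and whose other faces have degrees $\bar\mu$.*

### 1.3. The spin case

Let $\lambda$ be a strict partition of $n$. Write Schur's $Q$-function as $Q_\lambda=\sum_\rho 2^{\ell(\rho)}z_\rho^{-1}X^\lambda_\rho\,p_\rho$, summed over partitions $\rho$ of $n$ into odd parts. Take

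$$
P=\frac{n!}{X^\lambda_{1^n}}\sum_\rho\frac{X^\lambda_\rho}{z_\rho}\,p_\rho,
\qquad
G(z)=\frac1z\prod_i\frac{z^2-\lambda_i(\lambda_i-1)}{z^2-\lambda_i(\lambda_i+1)}. \tag{5}
$$

If $\mu$ has odd parts and size $k$, then (1) gives

$$
\mathrm{Ch}^{\rm spin}_\mu(\lambda)=n(n-1)\cdots(n-k+1)\,X^\lambda_{\mu\cup1^{n-k}}/X^\lambda_{1^n}.
$$

This is the normalized spin character of [M, MS]. The product in (5) is Petrov's generating function for the transition measure of a strict partition [P]. The odd free cumulants of $G$ vanish. For even $d$, put $r_d=R_d/2$.

**Theorem 3.** *For every nonempty partition $\mu$ into odd parts, $\widetilde{\mathrm{Ch}}{}^{\rm spin}_\mu$ is a polynomial in $r_2,r_4,\dots$ with nonnegative integer coefficients. Its weight is at most $|\mu|-\ell(\mu)+2$, where $r_d$ has weight $d$.*

For example, $\mathrm{Ch}^{\rm spin}_3=r_4+2r_2$ and $\mathrm{Ch}^{\rm spin}_5=r_6+18r_4+4r_2^2+24r_2$.

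The free cumulants of [MS] are obtained by replacing $\lambda_i(\lambda_i\pm1)$ with $(\lambda_i\pm\frac12)^2$ in (5). They agree with $2r_d$ up to terms of lower weight. So the weight bound in Theorem 3 is the approximate factorization property of [MS, §4], and the theorem refines that bound to an exact positive expansion. Matsumoto's conjecture [M] uses a third system of generators, again with the same leading terms. Theorem 3 does not settle positivity in those generators.

The proof also gives a Boolean version. For ordinary characters, it was conjectured by Rattan and Śniady [RŚ] and proved by Koshida [K].

**Theorem 4.** *In the Jack case, $(-\alpha)^{\ell(\mu)}\mathrm{Ch}_\mu\in\mathbb N[\alpha,\beta,-B_2,-B_3,\dots]$. In the spin case, $(-2)^{\ell(\mu)}\mathrm{Ch}^{\rm spin}_\mu\in\mathbb N[-B_2,-B_4,\dots]$.*

### 1.4. Method

The moments $M_k$ are eigenvalues of operators built from a Lax operator (Section 2). After expansion around $p=(1,0,0,\dots)$, the Lax operator has a right inverse. We use it to turn the eigenvalue equations into a fixed-point equation for the generating series of all the $\widetilde{\mathrm{Ch}}_\mu$ (Section 3). This equation contains one subtraction, and a simple cone of operators is stable under that subtraction (Section 4).

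The proofs use only standard facts about $J_\lambda$ and $Q_\lambda$ from [Mac, VI.10 and III.8], together with Hall's marriage theorem.

## 2. The Lax operator

We treat the two cases together. In the Jack case, let $I=\{1,2,3,\dots\}$. In the spin case, let $I=\{1,3,5,\dots\}$ and set $(\alpha,\beta)=(2,0)$.

On $\mathbb R[y,\,p_j:j\in I]$, define

$$
\pi f=f|_{y=0},\qquad Yf=yf,\qquad Sf=\frac{f-\pi f}{y}.
$$

Then $SY=1$ and $\pi Y=0$. Put

$$
L=\sum_{j\in I}\Big(p_jS^j+\alpha j\,Y^j\frac{\partial}{\partial p_j}\Big)-\beta\,y\frac{\partial}{\partial y}.
$$

**Proposition 5.** *In both cases, $\pi L^kP=M_kP$ for all $k\ge0$.*

In the Jack case, the operator and the proposition are due to Nazarov and Sklyanin [NS]. We give a proof that covers both cases. As in [SV], it views $L$ as a Dunkl operator in infinitely many variables.

*Proof.* **Step 1: reduction to a leading coefficient.** Use the scalar product

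$$
\langle y^ap_\rho,\,y^bp_\sigma\rangle=\delta_{ab}\,\delta_{\rho\sigma}\,\alpha^{\ell(\rho)}z_\rho .
$$

The adjoint of $Y$ is $S$, and the adjoint of $p_j$ is $\alpha j\,\partial/\partial p_j$. Hence $L$ is self-adjoint. It also preserves degree, where $\deg y=1$. Therefore $\pi L^k$ is self-adjoint on the degree-$n$ part of $\mathbb R[p_j:j\in I]$. The polynomials $P=P_\lambda$ with $|\lambda|=n$ form an orthogonal basis of this space.

Take $N\ge n$ and substitute $p_j=c\,(x_1^j+\dots+x_N^j)$, with $c=1$ in the Jack case and $c=2$ in the spin case. Then $P_\lambda$ becomes a nonzero multiple of $J_\lambda(x)$ or $Q_\lambda(x)$. Its lexicographically largest monomial is $x^\lambda$. For this proof, rescale $P$ so that $[x^\lambda]P=1$.

It suffices to show that $\pi L^kP$ has no monomial above $x^\lambda$ and that $[x^\lambda]\pi L^kP=M_k$. Indeed, a self-adjoint operator that is triangular in an orthogonal basis is diagonal in it.

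**Step 2: the operator in $N$ variables.** Let $f_i$ denote the specialization of $f$ at $y=x_i$. We have

$$
\sum_{j\ge1}s^jS^jf=s\,\frac{f(y)-f(s)}{y-s},
\qquad
x_i\partial_{x_i}f_i=\Big(y\partial_yf+c\sum_{j\in I}jy^j\partial_{p_j}f\Big)_i .
$$

At $s=y$, the first expression equals $y\partial_yf$. Summing it over $s=x_1,\dots,x_N$ gives, in the Jack case,

$$
(Lf)_i=\alpha x_i\partial_{x_i}f_i+\sum_{l\ne i}x_l\,\frac{f_i-f_l}{x_i-x_l},
\qquad
\pi Lf=\sum_i(f_i-\pi f). \tag{6}
$$

In the spin case, $L$ reverses parity in $y$. Suppose $f(-y)=\varepsilon f(y)$ with $\varepsilon=\pm1$. Subtracting the values at $s=-x_l$ from those at $s=x_l$ gives

$$
\begin{gathered}
(Lf)_i=\Big(x_i\partial_{x_i}+\frac{1-\varepsilon}2\Big)f_i+\sum_{l\ne i}x_l\Big(\frac{f_i-f_l}{x_i-x_l}+\frac{f_i-\varepsilon f_l}{x_i+x_l}\Big),\\
\pi Lf=(1-\varepsilon)\sum_if_i .
\end{gathered}\tag{7}
$$

Expand $x_l/(x_i\mp x_l)$ in the region $|x_1|\gg\dots\gg|x_N|$. Its constant term is $\mp1$ if $l<i$ and $0$ if $l>i$. Multiplication by any other term lowers a monomial in lexicographic order. By induction on $k$, no monomial above $x^\lambda$ occurs in $(L^kP)_i$ or in $\pi L^kP$.

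Moreover, on these polynomials $L$ acts on the coefficients $v_i=[x^\lambda]f_i$ by

$$
\begin{aligned}
v_i&\mapsto(\alpha\lambda_i-i+1)v_i+\sum_{l<i}v_l &&\text{(Jack)},\\
v_i&\mapsto\Big(\lambda_i+\frac{1-\varepsilon}2\Big)v_i+(1-\varepsilon)\sum_{l<i}v_l&&\text{(spin)}.
\end{aligned}
$$

**Step 3: the eigenvalues.** Now take $f=\sum_kz^{-k-1}L^kP$, so that $zf-Lf=P$. Put $g=[x^\lambda]\pi f$. We must show that $g=G(z)$.

In the Jack case, set $w_i=1+v_1+\dots+v_i$. Step 2 gives

$$
(z-\alpha\lambda_i+i-1)v_i=w_{i-1},\qquad (z+N)g=w_N .
$$

So $w_i/w_{i-1}$ is the $i$-th factor in (4), and $g=G(z)$.

In the spin case, let $u_i$ and $v_i$ be the coefficients belonging to the even and odd parts of $f$. Set $w_i=1+2(v_1+\dots+v_i)$. Step 2 gives

$$
zv_i=\lambda_iu_i,\qquad zu_i=w_{i-1}+(\lambda_i+1)v_i,\qquad zg=w_N .
$$

Hence $(z^2-\lambda_i(\lambda_i+1))v_i=\lambda_iw_{i-1}$. So $w_i/w_{i-1}$ is the $i$-th factor in (5), and again $g=G(z)$. ∎

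## 3. The fixed-point equation

Substitute $p_1=1-q_1$ and $p_j=-q_j$ for $j>1$. Then $P$ becomes a polynomial $F(q)$ with $F(0)=1$. It is invertible in

$$
V=\mathbb R[[y,\,q_j:j\in I]],\qquad \deg y=1,\quad\deg q_j=j .
$$

The Lax operator becomes $L=S-\Lambda$, where

$$
\Lambda=\sum_{j\in I}\Big(q_jS^j+\alpha j\,Y^j\frac{\partial}{\partial q_j}\Big)+\beta\,y\frac\partial{\partial y}. \tag{8}
$$

The operator $\Lambda$ preserves degree, while $S$ lowers it by one. Define

$$
\Psi=-\alpha\sum_{j\in I}j\,y^j\,\frac{\partial\log F}{\partial q_j}\in V .
$$

Since $\partial/\partial p_j=-\partial/\partial q_j$, definition (1) gives

$$
\alpha\,\widetilde{\mathrm{Ch}}_\mu=z_{\bar\mu}\,\big[y^{\mu_1}q_{\mu_2}\cdots q_{\mu_\ell}\big]\Psi . \tag{9}
$$

We identify an element of $V$ with the operator of multiplication by it. For an operator $A$, define $A^\circ$ by

$$
A^\circ f=Af-f\cdot A(1).
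$$

We say that $A$ *raises degree* if, for each $n$, it maps series of order at least $n$ to series of order at least $n+1$. Such an operator can be substituted into any formal power series.

**Theorem 6.** *There is a unique degree-raising operator $Z$ on $V$ satisfying*

$$
\boxed{\;Z=Y+Y(\Lambda+U^\circ)Z,\qquad\text{where } U=\sum_{d\ge2}R_d\,Z^{d-1}.\;} \tag{10}
$$

*For this operator, $\Psi=U(1)$.*

*Proof.* **Uniqueness.** Write $Z=\sum_{n\ge1}Z_n$ and $U=\sum_{n\ge1}U_n$, where the $n$-th terms raise degree by exactly $n$. Equation (10) says that

$$
Z_1=Y,\qquad Z_n=Y\Lambda Z_{n-1}+\sum_{\substack{a+b=n-1\\a,b\ge1}}YU_a^\circ Z_b\quad(n\ge2), \tag{11}
$$

$$
U_a=\sum_{d\ge2}R_d\sum_{n_1+\dots+n_{d-1}=a}Z_{n_1}\cdots Z_{n_{d-1}} . \tag{12}
$$

These finite sums determine the $Z_n$ recursively.

**A right inverse of the Lax operator.** Since $F$ does not involve $y$, it commutes with $S$, $Y$, $\pi$ and $y\partial_y$. Hence

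$$
\widehat L:=F^{-1}LF=S-\Lambda+\Psi .
$$

Using Proposition 5, we obtain

$$
\widehat L(1)=\Psi,\qquad \pi\widehat L^k(1)=M_k\quad(k\ge0). \tag{13}
$$

The operator $Y(\Lambda-\Psi)$ raises degree, so $E=1-Y(\Lambda-\Psi)$ is invertible. Put $T=E^{-1}Y$. Then $T$ raises degree, and

$$
T=Y+Y(\Lambda-\Psi)T. \tag{14}
$$

Since $SY=1$, we have $\widehat L=SE$. Together with (14) and $\pi Y=0$, this gives

$$
\widehat LT=1,\qquad \pi T=0. \tag{15}
$$

**Inverting the eigenvalue equations.** An element $f\in V$ is determined by the sequence $(\pi\widehat L^kf)_{k\ge0}$. To see this, let $f\ne0$ have lowest homogeneous component $f^{(n)}$, of degree $n$. The operator $\widehat L-S$ does not lower degree. So the component of degree $n-k$ of $\pi\widehat L^kf$ is $\pi S^kf^{(n)}=[y^k]f^{(n)}$. This is nonzero for some $k$.

We claim that

$$
\Psi=\sum_{d\ge2}B_d\,T^{d-1}(1). \tag{16}
$$

By the previous paragraph, it suffices to compare the two sides after applying $\pi\widehat L^k$. The left side gives $M_{k+1}$, by (13). By (13) and (15), $\pi\widehat L^kT^{d-1}(1)$ equals $M_{k+1-d}$ if $d\le k+1$ and vanishes otherwise. So the claim is equivalent to

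$$
M_{k+1}=\sum_{d=2}^{k+1}B_dM_{k+1-d}\qquad(k\ge0).
$$

This is the first equality of (3) multiplied by $G(z)$, so (16) holds.

**Passing to free cumulants.** Put

$$
m(s)=G(1/s),\qquad \mathcal B(s)=\sum_{d\ge2}B_ds^{d-1},\qquad \mathcal R(s)=\sum_{d\ge2}R_ds^{d-1}.
$$

These series have no constant term, and (3) reads

$$
m(s)=s+s\,\mathcal B(s)\,m(s),\qquad \mathcal B(s)=\mathcal R(m(s)).
$$

Define $Z=m(T)$ and $U=\mathcal B(T)$. Substituting $T$ for $s$ gives

$$
Z=T+TUZ,\qquad U=\mathcal R(Z).
$$

By (16), $U(1)=\Psi$, so $U^\circ=U-\Psi$. Multiply the first identity on the left by $E$ and use $ET=Y$:

$$
Z-Y(\Lambda-\Psi)Z=Y+YUZ .
$$

This is (10). ∎

## 4. Positivity

Now regard $\alpha,\beta,R_2,R_3,\dots$ as independent indeterminates, and let $\Bbbk$ be the polynomial ring they generate over $\mathbb Z$. The recursion (11)–(12) defines $\Bbbk$-linear operators $Z_n$ and $U_n$ on $\Bbbk[y,\,q_j:j\in I]$. It therefore defines a universal series

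$$
\Psi^{\rm univ}=\sum_{n\ge1}U_n(1).
$$

By Theorem 6, substituting the actual values of $\alpha,\beta,R_d$ into $\Psi^{\rm univ}$ gives $\Psi$.

Write $f\ge g$ if $f-g$ has nonnegative coefficients in all the variables $\alpha,\beta,R_d,y,q_j$. Let $\mathcal C$ be the set of $\Bbbk$-linear operators $A$ such that

$$
A(fg)\ \ge\ f\,A(g)\ \ge\ 0\qquad\text{for all }f,g\ge0 .
$$

**Lemma 7.** *The set $\mathcal C$ is closed under sums, under composition, and under $A\mapsto A^\circ$. It contains $\Lambda$, and it contains multiplication by any polynomial that is $\ge0$.*

*Proof.* Closure under sums and the statement about multiplications are clear. Members of $\mathcal C$ preserve $\ge$. So for $A,A'\in\mathcal C$ and $f,g\ge0$,

$$
AA'(fg)\ge A(f\,A'g)\ge f\,AA'g\ge0 .
$$

This proves closure under composition.

For $A\in\mathcal C$, the defining inequality applied to $g\cdot1$ gives $A^\circ g=A(g\cdot1)-gA(1)\ge0$. Also,

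$$
A^\circ(fg)-fA^\circ g=A(fg)-fAg\ge0 .
$$

Thus $A^\circ\in\mathcal C$.

The derivations $\partial/\partial q_j$ and $y\,\partial/\partial y$ belong to $\mathcal C$ by the Leibniz rule. So does $S$, because $S(fg)-fSg=(Sf)(\pi g)$. On any given polynomial, only finitely many terms of (8) are nonzero. Hence $\Lambda\in\mathcal C$. ∎

**Proof of Theorems 1 and 3.** By Lemma 7 and induction on (11)–(12), all $Z_n$ and $U_n$ lie in $\mathcal C$. In particular $U_n(1)\ge0$. Therefore

$$
\mathcal K^I_\mu:=z_{\bar\mu}\,[y^{\mu_1}q_{\mu_2}\cdots q_{\mu_\ell}]\,U_{|\mu|}(1)\ \in\ \mathbb N[\alpha,\beta,R_2,R_3,\dots].
$$

By (9), this polynomial specializes to $\alpha\,\widetilde{\mathrm{Ch}}_\mu$. By (12), each of its monomials contains some $R_d$.

For homogeneity, give $\alpha,\beta,R_d$ the weights $2,1,d$. Give $y$ weight $-1$ and $q_j$ weight $1-j$. Every term of $\Lambda$ has weight $1$. By induction, $Z_n$ has weight $-1$ and $U_n$ has weight $1$. So $\mathcal K^I_\mu$ is homogeneous of weight

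$$
1+\mu_1+\sum_{i\ge2}(\mu_i-1)=|\mu|-\ell(\mu)+2 .
$$

For $I=\{1,2,3,\dots\}$, this proves Theorem 1 with $\mathcal K_\mu=\mathcal K_\mu^I$.

For $I=\{1,3,5,\dots\}$, substitute $\alpha=2$ and $\beta=0$, with $R_d=2r_d$ for even $d$ and $R_d=0$ for odd $d$. The result is $2\,\widetilde{\mathrm{Ch}}{}^{\rm spin}_\mu$. Its coefficients are even, because each monomial contains some $R_d$. Dividing by $2$ proves Theorem 3. ∎

**Proof of Theorem 4.** Put $\Phi=-\Psi$. Equations (14) and (16) become

$$
T=Y+Y(\Lambda+\Phi)T,\qquad \Phi=\sum_{d\ge2}(-B_d)\,T^{d-1}(1).
$$

They determine $T$ and $\Phi$ degree by degree, and they involve no subtraction in the variables $\alpha,\beta,-B_d$. By (9), $-\alpha\widetilde{\mathrm{Ch}}_\mu\in\mathbb N[\alpha,\beta,-B_2,-B_3,\dots]$. Equation (2) gives

$$
(-\alpha)^{\ell}\mathrm{Ch}_\mu=\sum_\Pi\alpha^{\ell-|\Pi|}\prod_{b\in\Pi}\big(-\alpha\,\widetilde{\mathrm{Ch}}_{(\mu_i)_{i\in b}}\big),
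$$

which proves the claim. In the spin case, the odd $B_d$ vanish because $G$ is odd. ∎

**Example.** In the Jack case, $U_1=R_2Y$ and $U_2=R_2Y\Lambda Y+R_3Y^2$. So $U_1^\circ=0$ and $U_2^\circ(y)=R_2(\beta y^3+yq_2)$. The first term of $\Psi$ that is nonlinear in the $R_d$ is

$$
R_2\,YU_2^\circ(y)=R_2^2(\beta y^4+y^2q_2).
$$

It gives the term $\beta R_2^2$ of $\mathcal K_4$ and the term $2R_2^2$ of $\mathcal K_{2,2}$, in agreement with the tables in [L].

## 5. The coefficients count expanders

In this section $I=\{1,2,3,\dots\}$. We first encode expanders by spanning trees. We then show that (10) describes the construction of a map along such a tree.

### 5.1. Spanning trees

Place a *root point* inside the root corner of a map $\mathfrak m$. A spanning tree $\tau$, thickened in the ribbon graph, is a disc. Its *tour* runs once around the boundary of this disc, starting at the root point and following the root's orientation.

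Edges outside $\tau$ are *external*. The tour crosses both ends of every external edge. It first meets a tree edge at the end nearer the root. The tours of two spanning trees coincide until they first meet an edge that belongs to exactly one of the trees.

Call $\tau$ *admissible* if every external edge is met first at its black end. For orientable maps, the next lemma is a result of Kálmán and Tóthmérész [KT], building on work of Bernardi. The proof below does not use orientability.

**Lemma 8.** *For every spanning tree of $\mathfrak m$, exactly one admissible spanning tree has the same degrees at the black vertices.*

*Proof.* **Existence.** Given a spanning tree, list all edges of $\mathfrak m$ in the order in which its tour first meets them. Write $0$ for an external edge first met at its black end, and for a tree edge first met at its white end. Write $1$ for every other edge. Among the trees with the prescribed black degrees, choose $\tau$ whose word is lexicographically smallest.

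Suppose that an external edge $e$, with white end $w$ and black end $v$, is met first at $w$. Let $e'$ be the first edge of the path in $\tau$ from $v$ to $w$. Then $\tau'=\tau+e-e'$ is a spanning tree with the same black degrees. The two tours agree until they meet $e$ or $e'$.

If $e$ comes first, its letter is $1$ for $\tau$ and $0$ for $\tau'$. Suppose instead that $e'$ comes first. It cannot be the parent edge of $v$, for then $w$ would lie outside the subtree of $v$, and the tour would meet $e$ first at $v$. So $e'$ is first met at its black end, and its letter is $1$ for $\tau$ and $0$ for $\tau'$. Both cases contradict minimality. Hence $\tau$ is admissible.

**Uniqueness.** Suppose that $\tau\ne\tau'$ are admissible and have the same black degrees. Let $e$ be the edge at which their tours first differ, say $e\in\tau\setminus\tau'$. It is met at its black end, because $\tau'$ is admissible. Let $C$ be the vertex set of the component of $\tau-e$ that contains the root.

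Consider any other edge from a black vertex in $C$ to a white vertex outside $C$. It is external to $\tau$. By admissibility, its black end is met before the tour leaves $C$ along $e$. So this edge is external to $\tau'$ as well.

It follows that the edges of $\tau'$ with black end in $C$ form a forest on $C$. There are at most $|C|-1$ of them. But $\tau$ has $|C|$ edges with black end in $C$, namely $e$ and the $|C|-1$ edges inside $C$. This contradicts the equality of degrees. ∎

For a black vertex $v$, let $a_\tau(v)$ be its number of children, and let $\tau_v$ be the subtree consisting of $v$ and its descendants. The function $a_\tau$ and the black degrees of $\tau$ determine each other.

Call $\tau$ *linked* if, for every non-root black vertex $v$, some external edge joins a white vertex of $\tau_v$ to a black vertex outside $\tau_v$.

**Lemma 9.** *The assignment $\tau\mapsto d=a_\tau+1$ is a bijection from linked admissible spanning trees of $\mathfrak m$ to functions $d$ that make $(\mathfrak m,d)$ an expander.*

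*Proof.* For a function $a$ on black vertices, write $a(A)=\sum_{v\in A}a(v)$.

Let $\tau$ be linked and admissible. Every black vertex has a child, so $d\ge2$. The children of vertices in $A$ lie in $\mathcal N(A)$. Hence $a_\tau(A)\le|\mathcal N(A)|$, with equality when $A$ contains all black vertices.

Suppose equality holds for a nonempty proper subset $A$. Then every neighbour of $A$ has its parent in $A$. So $A$ is closed under taking grandparents, and it contains the root. Let $v$ be the first black vertex outside $A$ reached by the tour. No black vertex of $\tau_v$ is in $A$.

Since $\tau$ is linked, an external edge joins a white vertex $w\in\tau_v$ to a black vertex $u\notin\tau_v$. By admissibility, $u$ is reached before $v$, so $u\in A$. Then $w$ is a neighbour of $A$ whose parent is not in $A$, a contradiction. So $(\mathfrak m,d)$ is an expander.

Conversely, let $(\mathfrak m,d)$ be an expander and put $a=d-1$. By Hall's theorem, we can assign each white vertex to an adjacent black vertex so that each $v$ receives $a(v)$ of them.

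Grow a tree, starting with the root vertex and its assigned white vertices. Suppose the set $A$ of black vertices not yet included is nonempty. Since $|\mathcal N(A)|>a(A)$, some $v\in A$ is adjacent to a white vertex already included. Attach $v$ there, with its assigned white vertices as children. This process ends with a spanning tree in which each black vertex $v$ has $a(v)$ children.

By Lemma 8, there is a unique admissible $\tau$ with $a_\tau=a$. To see that it is linked, take a non-root black vertex $v$ and let $A$ consist of the black vertices outside $\tau_v$. There are exactly $a(A)$ white vertices outside $\tau_v$. Since $|\mathcal N(A)|>a(A)$, some white vertex of $\tau_v$ is adjacent to $A$, necessarily by an external edge. ∎

**Definition of $h$ and $t$.** Given an expander, start from its tree $\tau$. Add the external edges in the order in which the tour crosses their white ends. Each addition changes the number of faces by $+1$, $0$ or $-1$. Let $t$ be the number of additions with change $0$, and $h$ the number with change $-1$. By Euler's formula, $2h+t$ is the Euler genus of $\mathfrak m$.

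### 5.2. Proof of Theorem 2

By Lemma 9 and the definition of $\mathcal K_\mu$, it suffices to prove

$$
\Psi^{\rm univ}=\sum_{(\mathfrak m,\tau)}\Big(\frac\alpha2\Big)^h\beta^{\,t}\;y^{\deg(\text{root face})}\prod_{\text{other faces }f}q_{\deg f}\prod_{v\text{ black}}R_{a_\tau(v)+1}. \tag{17}
$$

The sum is over maps with a linked admissible spanning tree.

**Building a map.** Every map with an admissible tree arises exactly once from the following procedure. Take a rooted plane tree with a black root, and walk along its tour. At each white corner, attach any number of ribbons, one after another. Each ribbon has its white end just behind the walker. Its black end is placed in an already passed black corner of the current ribbon graph, and it is glued in one of two ways, twisted or not. The root corner is the first corner passed, and only its part after the root point may be used.

No ribbon is ever attached to the remaining part of the tour. So the walker and the root point always lie on the same face, and all black corners of the other faces have been passed.

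Record the *state* as the monomial $y^i\prod_fq_{\deg f}$. Here $i$ counts the passed black corners of the root face, and $f$ ranges over the other faces. The initial state is $1$, and the final state is the face monomial in (17). Passing a black corner of the tree acts on the state by $Y$.

**Attaching a ribbon.** A new ribbon divides a passed black corner into two. There are three possibilities.

1. The corner is the $j$-th one on the root face, counted backwards from the walker, with $1\le j\le i$. One gluing cuts off a face of degree $j$. This multiplies the state by $q_jy^{1-j}$ and has weight $1$.
2. The other gluing at any of these $i$ corners leaves the number of faces unchanged. This multiplies the state by $y$ and has weight $\beta$.
3. The corner lies on another face, of degree $j$. All $2j$ choices of corner and gluing merge that face with the root face. Each replaces $q_j$ by $y^{j+1}$ and has weight $\alpha/2$.

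By (8), the weighted sum of these possibilities is exactly the operator $Y\Lambda$.

**The recursion.** Let $Z'$ be the weighted sum of all ways to pass the black corner preceding a white child and then tour that child's subtree. The sum includes the choice of the subtree. We impose the linking condition at each of its black vertices, and give a black vertex with $a$ children the weight $R_{a+1}$. Put $U'=\sum_{a\ge1}R_{a+1}(Z')^a$.

The decomposition below shows, by induction on the number of edges added, that these sums depend only on the initial state. They are therefore linear operators on states, and the right side of (17) is $U'(1)$.

Consider a visit to a non-root black vertex $v$, up to but excluding its last corner. A black leaf is never linked, so $v$ must have a child. Without the linking condition at $v$ itself, the visit contributes $U'$.

The condition at $v$ fails exactly when every ribbon attached during the visit has its black end in $\tau_v$. Such a visit is precisely the construction of a separate map with a linked admissible tree, rooted at the point where the tour first reaches $v$. It leaves earlier corners and faces untouched, and it multiplies the state by the face monomial of that separate map. These visits together contribute multiplication by $U'(1)$.

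The visits satisfying the condition at $v$ therefore contribute $(U')^\circ$. Passing the last corner of $v$ then contributes $Y$.

At a white vertex, the walker performs an arbitrary sequence of ribbon attachments and visits to black children. Hence

$$
Z'=\sum_{k\ge0}\big(Y\Lambda+Y(U')^\circ\big)^kY=Y+Y\big(\Lambda+(U')^\circ\big)Z' .
$$

So $Z'$ satisfies (10). By the recursion (11)–(12), $Z'=Z$ and $U'=U$. This proves (17). ∎

**Remark.** In case 3, we may instead give the untwisted gluing weight $1$ and the twisted gluing weight $\alpha-1$, with twisting measured relative to the disc of $\tau$. The proof is unchanged. At $(\alpha,\beta)=(1,0)$ only orientable maps then survive, each with weight $1$, and we recover the theorem of [DFS]. Weighting edges by their effect on faces is an idea of La Croix [LC]. Its description by operators of the form (8) is due to Chapuy and Dołęga [CD].
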